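\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\Mg}{\overline{\mathcal M}_g}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Hom}{Hom}

\title{Semistable Principal Bundles on Degenerating Curves\\ (in all characteristics)}
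\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $H$ be a split semisimple group of rank $r$. For a fixed smooth projective curve $X$ in characteristic $p$, Balaji and Parameswaran \cite{BP} constructed the moduli space $M_X(H)$ of semistable $H$-bundles and deduced its projectivity from a semistable reduction theorem. They need $p$ to exceed a bound attached to a representation of $H$.

For smooth curves this bound is no longer needed. G\'omez, Langer, Schmitt and Sols \cite{GLSS} constructed $M_X(H)$ as a quasi-projective variety in every characteristic, and semistable reduction was settled in \cite{He1} and \cite{AHH} (see also \cite{GHZ}).

Less is known when the curve acquires nodes. Vector bundles are treated in \cite{Gi} and \cite{Pa}, and orthogonal and symplectic bundles in \cite{Fa}. For general groups, the constructions known to us are in characteristic zero. They include the singular bundles of Schmitt and Mu\~noz Casta\~neda \cite{Sm,MS}, the complete stacks of Solis \cite{So}, and Balaji's degeneration to a curve with one node \cite{Ba}. For particular groups there are also compactifications by conformal blocks \cite{BG,Wi,ZZ}. In small characteristic a semistable $H$-bundle can have unstable associated vector bundles, so the usual reduction to $SL(n)$ fails.

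In this paper both conclusions of \cite{BP} are extended to degenerating curves, for every semisimple group and in every characteristic, mixed characteristic included. The limits are genuine $H$-bundles on nodal curves. Semistability for them (Definition \ref{ss}) is Ramanathan's inequality with one correction term for each node.

\medskip\noindent{\bf Theorem \ref{red}} ({\em Semistable reduction}). Let $A$ be a complete discrete valuation ring with algebraically closed residue field and quotient field $K$. Let $\cX$ be a nodal curve over $A$ with smooth generic fibre $X_K$, and let $E_K$ be a semistable $H$-bundle on $X_K$. After a finite extension of $K$, and after replacing each node of $\cX$ by a chain of at most $r$ projective lines, $E_K$ extends to an $H$-bundle with semistable closed fibre.

\medskip
Every smooth projective curve over $K$ has such a model after a finite extension. If $\cX$ is smooth no lines are inserted, and we recover the reduction theorem of \cite{BP} with no condition on $p$.

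Now fix $g\ge2$ and $\tau\in\pi_1(H)$. Let $\Mg$ be the stack of stable curves over $\Z$. Let $\cF$ be the stack of semistable $H$-bundles of type $\tau$ on Deligne--Mumford semistable curves of genus $g$, and let $L$ be the inverse determinant of cohomology of the adjoint bundle.

\medskip\noindent{\bf Theorem \ref{mod}.} The morphism $\cF\to\Mg$ factors as $\cF\xrightarrow{\phi}M\to\Mg$, where:
\begin{enumerate}
\item[(a)] $M$ is normal and projective over $\Mg$, with connected fibres of pure dimension $(g-1)\dim H$;
\item[(b)] $\phi$ is surjective, $\phi_*\cO_{\cF}=\cO_M$, and a power of $L$ descends to a relatively ample line bundle on $M$;
\item[(c)] for a smooth curve $X$ over any algebraically closed field, the component $M_X(H)^\tau$ maps finitely and bijectively to the fibre of $M$ over $X$;
\item[(d)] if $H$ is simple and simply connected, then over every \'etale chart of $\Mg$, any morphism from $\cF$ to a separated scheme factors uniquely through $M$.
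\end{enumerate}

Property (b) determines $M$. We do not prove that $M$ is flat over $\Mg$, and we do not prove (d) for the other groups.

The argument differs from that of \cite{BP} in never requiring an associated vector bundle to be semistable. Each extension of $E_K$ defines a lattice in the line $L_{E_K}$, and the semistable extensions turn out to be those with the smallest lattice. These lattices form a line bundle on a projective model of the generic moduli space. We construct its sections on each fibre of characteristic $p$ by invariant theory. The semiampleness theorems of Cascini--Tanaka \cite{CT} and Witaszek \cite{Wt} then carry us from the fibres to the family.

Several ideas are borrowed. Voronoi cells appear in the compactified Jacobians of Oda and Seshadri \cite{OS}. Chains of lines and cyclic covers of a node are used in \cite{Gi,Fa,So,MT}. The surface $ab=\pi$ of \S5 comes from \cite{He2,AHH}, the tensor of \S7 from \cite{GLSS}, and the finite cover of \S9 from Seshadri \cite{Se}.

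The paper is arranged as follows. Semistability is defined in \S3. In \S4 and \S5 we compare the extensions of a given bundle, and in \S6 we prove the reduction theorem. Theta functions are constructed in \S7 and glued in \S8. The space $M$ is constructed in \S9.

\section{Notations and Conventions}

{\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{enumerate}
\item $H$ is a split semisimple group over $\Z$, with maximal torus $T$, Borel subgroup $B\supset T$ and cocharacter lattice $Y$. We put $V={\rm Lie}\,H$ and $n=\dim H$. The adjoint bundle of an $H$-bundle $E$ is written $\cE$. Its determinant is trivial.

\item Put $(\lambda,\mu)=\sum_\alpha\alpha(\lambda)\alpha(\mu)$, summed over the roots, and $q(\lambda)=(\lambda,\lambda)/2$. We use this form to regard characters as elements of $Y_\Q$. The {\em Voronoi cell} and its norm are
\[
\Omega=\{\theta\in Y_{\mathbf R}:(\theta,\lambda)\le q(\lambda)\ \ \forall\lambda\in Y\},\qquad \|\mu\|=\max_{\theta\in\Omega}(\theta,\mu).
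\]
Thus $\Omega$ consists of the points for which $0$ is a nearest lattice point. We have $\|\lambda\|\le q(\lambda)$ on $Y$ and $|\alpha(\theta)|\le1$ on $\Omega$. Fix $N>0$ such that the vertices of $N\Omega$ lie in $Y$. Let $V_\Omega$ be the sum of the Weyl modules whose highest weights are the dominant vertices of $N\Omega$.

\item $A$ is a complete discrete valuation ring with uniformiser $\pi$, quotient field $K$ and algebraically closed residue field $k$. A {\em trait} is the spectrum of such a ring. The valuation $\val$ is extended to $\bar K$.

\item Nodal curves are projective and geometrically connected. The normalisation $\wt X$ of $X$ has components $X_v$. A node $e$ has preimages $e^+,e^-$, and $D$ is the set of all these preimages. A family is {\em equisingular} if it is obtained by gluing pairs of disjoint sections of a smooth family.

A {\em modification} is a morphism $f:X'\to X$ of nodal curves, or of families of them, with $Rf_*\cO=\cO$. It contracts trees of projective lines. Over an algebraically closed field it is a specialisation of the identity of $X$: smooth all the nodes except one on each chain lying over a node of $X$.

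\item For a nodal curve $\cX/S$, let $\cB$ be the stack of $H$-bundles on modifications of $\cX$. It is algebraic and locally of finite type over $S$. It carries the line bundle $L_E=\det R\Gamma(\cE)^{-1}$, which is unchanged when $E$ is pulled back to a further modification. The {\em type} of $E$ is the sum of its degrees in $\pi_1(H)$ over all components. It is locally constant.

\item A {\em filtration} $\nu$ of an $H$-bundle on a connected scheme consists of a dominant $\lambda\in Y_\Q$, called its type, and a reduction to the parabolic subgroup $P(\lambda)$. It induces a decreasing filtration $\Fil^t$ on every associated vector bundle. We write $\ord_\nu u$ for the largest $t$ with $u\in\Fil^t$. On a smooth curve we put $\deg\nu=\int\deg\Fil^t\cE\,dt$.

\item Two filtrations over a geometric point are split by a common maximal torus. This defines $(\nu,\nu')$ and $d(\nu,\nu')=\|\nu-\nu'\|$. We have
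\begin{equation}\label{dist}
N\,d(\nu,\nu')=\max_{0\ne u\in V_\Omega}|\ord_\nu u-\ord_{\nu'}u|.
\end{equation}
Hence $d$ satisfies the triangle inequality and does not increase under specialisation.
\end{enumerate}}

The following known results are used repeatedly. They hold in every characteristic.

\begin{enumerate}
\item[(F1)] An $H$-bundle on the complement of finitely many points of codimension two in a regular two-dimensional scheme extends uniquely \cite[6.13]{CS}. Since $H$ is affine, isomorphisms of $H$-bundles extend across closed sets of depth at least two.

\item[(F2)] A morphism from a nodal curve over $K$ to a projective $A$-scheme extends, after a finite extension of $K$, to a nodal model of the curve. Given smooth marked points can be kept smooth and disjoint. This is the properness of the stack of stable maps \cite{AO}.

\item[(F3)] Let $C$ be a smooth curve or the spectrum of a field. The $\Gm$-equivariant $H$-bundles on $C\times\A^1$ are the Rees bundles of filtrations of integral type \cite[\S1]{He2}. The adjoint bundle of a Rees bundle is $\sum_t s^{-t}\Fil^t\cE[s]$.

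\item[(F4)] A bundle on a smooth projective curve of genus $g$ has a canonical filtration. If $\kappa$ is its type, its degree is $(\kappa,\kappa)$, and the graded bundle has the same $\kappa$. The condition $(\kappa,\kappa)\le c$ defines an open substack of $\Bun_H$, quasi-compact over a noetherian base. The codimension of its complement tends to infinity with $c$. The unstable locus has codimension at least $g$. The components of $\Bun_H$ are indexed by $\pi_1(H)$. See \cite{Be,HN,Sc,DS}.

\item[(F5)] On a smooth curve, semistable bundles have a quasi-projective moduli space $M_X(H)$, which is a good quotient. Its points are the classes of the equivalence relation generated by passing to the graded bundle of a filtration of degree zero \cite{GLSS}.
\end{enumerate}

\section{Semistable bundles on nodal curves}

Let $X$ be a nodal curve over an algebraically closed field. A filtration on $\wt X$ means one on each $X_v$, with no compatibility at the nodes. Its degree is the sum of the degrees.

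\begin{defn}\label{ss}\rm An $H$-bundle on $X$ is {\em semistable} if every filtration $\nu$ of its pull-back to $\wt X$ satisfies
\[
\deg\nu\le\sum_e d(\nu_{e^+},\nu_{e^-}).
\]
\end{defn}

For smooth $X$ this is Ramanathan's definition. For $SL(2)$ and irreducible $X$, it says that the degree of a line subbundle on $\wt X$ is at most the number of nodes at which its two fibres differ. This is the usual condition for vector bundles.

We also need degenerate gluings. Let $\cP\to\Bun_H(\wt X)$ be the product, over the nodes, of the projective bundles of lines
\[
[g_e]\subset k\oplus\Hom\bigl(\wt E_{e^+}(V_\Omega),\wt E_{e^-}(V_\Omega)\bigr),
\]
and put $L^+=L^N\otimes\cO(1,\dots,1)$. For a point $(\wt E,g)$ of $\cP$ set
\[
w(\nu)=\deg\nu+\frac1N\sum_e\ord_\nu g_e .
\]
We call the point semistable if $w(\nu)\le0$ for all $\nu$. A bundle on $X$ gives the point with $g_e=(1,\text{gluing map})$. In that case $\ord_\nu g_e=-Nd(\nu_{e^+},\nu_{e^-})$, so the two notions agree.

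For $c\ge0$, define $\deg_c\nu$ and $w_c(\nu)$ by replacing $\deg\Fil^t\cE$ with $\max(\deg\Fil^t\cE,-c)$ on each $X_v$.

\begin{lem}\label{fan} Semistability can be tested on a finite set of types which depends only on $H$ and the dual graph. For a semistable point of $\cP$ and $c$ large, $w_c(\nu)\le0$ for all $\nu$.
\end{lem}

\pf Every filtration is given by reductions to $B$ and dominant elements $\lambda_v$. Fix the reductions and let $(\lambda_v)$ vary. Then $\ord_\nu g_e$ is the minimum of some linear forms from a fixed finite list. The functions $\deg$ and $\deg_c$ are linear as long as the order of the numbers $\alpha(\lambda_v)$ is fixed.

So there is a rational fan, independent of the point and of the reductions, on whose cones $w$ and $w_c$ are linear. It suffices to test integral generators of its rays. For such a generator, either $w_c=w$ or $w_c\le C-c$. Here $C$ depends only on the point, because the degrees of subbundles of $\cE$ are bounded above. Q.E.D.

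\begin{lem}\label{pull} The pull-back of a semistable bundle to a modification is semistable.
\end{lem}

\pf By the triangle inequality, it suffices to prove $\deg\nu\le-d(\nu_0,\nu_\infty)$ for a filtration of the trivial bundle on $\mathbf P^1$. Such a filtration is a map $\mathbf P^1\to H/P(\lambda)$, of degree $-\deg\nu$ for the ample class defined by $\lambda$.

Choose a maximal torus fixing $\nu_0$ and $\nu_\infty$. As in \cite{FW}, Borel's fixed point theorem degenerates the image to a connected torus-stable curve through both points. This curve contains a chain of invariant lines joining them. An invariant line joins some $\mu$ to a reflection $s_\beta\mu$, and its degree is
\[
|(\mu,\beta^\vee)|=|\beta(\mu)|\,q(\beta^\vee)\ge\|\mu-s_\beta\mu\|.
\]
Summing along the chain gives the inequality. Q.E.D.

\begin{prop}\label{open} Let $\cX$ be a nodal curve over a noetherian scheme $S$. Semistable bundles form an open substack $\cB^{ss}\subset\cB$. Let $\cU\subset\cB^{ss}$ be the open part where the modification only replaces nodes by chains of at most $r$ lines. Then $\cU$ is quasi-compact.
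\end{prop}

\pf In an equisingular family, the filtrations of a given type and of positive degree form a scheme of finite type. By Lemma \ref{fan} and stratification of the base, instability is therefore a constructible condition.

Suppose that the generic fibre of a family over a trait has a destabilising filtration. Extend it by (F2) to a model of the normalisation, marked by $D$, and glue the marked sections again. On the closed fibre the total degree is unchanged. The distance is zero at the new nodes and has not increased at the old ones. So a pull-back of the closed fibre is unstable, and by Lemma \ref{pull} so is the closed fibre. This proves openness.

The curves occurring in $\cU$ form a bounded family. Apply Definition \ref{ss} to the canonical filtration on one component and the trivial filtration on the others. We get $(\kappa_v,\kappa_v)\le C\|\kappa_v\|$ with a uniform $C$, and (F4) applies. Q.E.D.

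\section{Heights and standard models}

Let $\cY$ be a stack over $A$ with a line bundle, and let $y\in\cY(K)$. A {\em model} of $y$ is an extension of $y$ to the valuation ring of a finite extension of $K$. Fix a non-zero vector in the line at $y$. The {\em height} $h$ of a model is the valuation of this vector with respect to the lattice given by the model. (This is unrelated to the height of a representation in \cite{BP}.)

Let $\cX$ be a nodal curve over $A$ and $E_K$ a bundle on $X_K$. By models of $E_K$ we mean models in $(\cB,L)$. Any two of them can be pulled back to a common curve, by (F2). We then have
\[
h(E')-h(E)=\chi(\cE/\cG)-\chi(\cE'/\cG)
\]
for any coherent $\cG\subset\cE\cap\cE'$ with the same generic fibre. Lengths are normalised by $\val$. This difference is additive in exact sequences and depends only on the formal neighbourhood of the locus where the two models differ.

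We first compute it for $T$-bundles. A node with equation $xy=t$ has {\em length} $n_e=\val t\in(0,\infty]$. Let $E$ be a $T$-bundle with degrees $d_v\in Y$ on the components of the closed fibre. Let $E'$ be its twist by a vertical Cartier divisor with normalised multiplicities $\varphi_v\in Y_\Q$. For a node oriented from $v$ to $v'$ we have $\varphi_{v'}-\varphi_v=n_es_e$, with {\em slope} $s_e\in Y$. If $n_e=\infty$, then $\varphi_v=\varphi_{v'}$ and the node contributes nothing below. Riemann--Roch on a resolution of the surface, summed over the roots, gives
\begin{equation}\label{ab}
h(E')-h(E)=-\sum_v(\varphi_v,d_v)+\sum_e n_eq(s_e).
\end{equation}

We call $E$ {\em balanced} on a set of components if there are $\theta_e\in\Omega$, indexed by the oriented nodes and changing sign with the orientation, such that $d_v=\sum_{e\to v}\theta_e$ for each $v$ in the set. This property survives pull-back to a modification: keep $\theta_e$ constant along inserted chains and put it equal to zero on tails.

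\begin{lem}\label{bal} Let $E,E'$ be models of $E_K$. Then $h(E)\le h(E')$ in each of the following cases.
\begin{enumerate}
\item[(a)] $E$ comes from a $T$-bundle balanced on all components.
\item[(b)] The models agree away from finitely many closed points $z\in\cX$. Over each $\Spec\widehat\cO_z$, the model $E$ comes from a $T$-bundle balanced on the components contracted to $z$.
\end{enumerate}
\end{lem}

\pf The $T$-structure gives a reduction of $E$ to $B$, and hence a rational reduction of $E'$. The latter becomes regular on a further modification. In case (b) this uses a blow-up supported over $z$, which descends from the completion and is dominated by a nodal model.

By additivity we may replace both $B$-bundles by their quotient $T$-bundles. In \eqref{ab} we then have
\[
\sum_v(\varphi_v,d_v)=\sum_e n_e(\theta_e,s_e)\le\sum_e n_eq(s_e).
\]
Q.E.D.

Suppose that $\cX$ is equisingular. A model $\wt E$ on its normalisation determines a model in $\cP$. Let $h^+(\wt E)$ be its height for $L^+$, divided by $N$. By the Cartan decomposition the gluing at $e$ is, in suitable frames, an element of $T$ of valuation $\mu_e\in Y_\Q$. Then
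\[
h^+(\wt E)=h(\wt E)+\sum_e\|\mu_e\|.
\]
Every model $E'$ of $E_K$ gives such a model $\wt E'$: restrict it to the complement of finitely many closed points and extend by (F1).

\begin{prop}\label{std} For every model $E'$ there is a model $E$ with $h(E)\le h(E')$, defined on a curve obtained from $\cX$ by replacing each node with a chain of at most $r$ lines.

If $\cX$ is equisingular, then $h(E')\ge h^+(\wt E')$, and every model $\wt E$ on the normalisation arises from such an $E$ with $h(E)=h^+(\wt E)$.
\end{prop}

\pf Away from a finite set of closed points, which we take to contain the nodes of the closed fibre, $E'$ is a bundle on $\cX$. Let $z$ be one of these points. We show that $E'$ reduces to $T$ on the punctured spectrum of $\widehat\cO_z$, and that the reduction has a balanced extension over a short chain. Formal gluing then defines $E$, and Lemma \ref{bal}(b) gives the inequality. At a smooth point the bundle is trivial by (F1), and we extend it trivially.

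Suppose that $\widehat\cO_z=A[[x,y]]/(xy-\pi^m)$. The regular ring $A[[x_1,y_1]]/(x_1y_1-\pi)$, with $x=x_1^m$ and $y=y_1^m$, gives a $\mu_m$-torsor over the punctured spectrum. By (F1) the bundle extends to a $\mu_m$-equivariant bundle over this ring. Since $\mu_m$ is linearly reductive and $H$ is smooth, the extension is determined by its closed fibre, that is, by a homomorphism $\mu_m\to H_k$.

This homomorphism is conjugate into $T$ even when $p\mid m$ (cf.\ \cite{MT}). Indeed $\chi(H/B,\cO)=1$, so $\mu_m$ has a fixed point on $H/B$ by the concentration theorem \cite{Th}, and a diagonalisable subgroup of $B$ is conjugate into $T$.

If instead $\widehat\cO_z=A[[x,y]]/(xy)$, the bundle is trivial on each branch. The Cartan decomposition of the gluing then gives a reduction to $T$.

In both cases the $T$-bundle is the twist of the trivial one with multiplicities $0$ and $\mu$ on the two branches of the closed fibre. After a finite extension, a toric modification subdivides the node into nodes of any prescribed rational lengths $n_0,\dots,n_j$ with the correct sum; we take $n_0=\infty$ in the second case. Slopes $\lambda_i\in Y$ with $\sum n_i\lambda_i=\mu$ define an extension, which has degree $\lambda_i-\lambda_{i-1}$ on the $i$-th line. If all $\lambda_i$ are lattice points nearest to a single point $c$, the extension is balanced, with $\theta_i=c-\lambda_i$.

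In the first case we use the Delaunay cells, which are the convex hulls of such sets of nearest points and cover $Y_{\mathbf R}$. By Carath\'eodory's theorem, $\mu/m$ is a rational convex combination of at most $r+1$ vertices of one cell. This gives the $\lambda_i$ and the $n_i$.

In the second case choose $c\in\Omega$ with $(c,\mu)=\|\mu\|$. Then $\mu$ lies in the normal cone of $\Omega$ at $c$. So $\mu=\sum_{i=1}^jn_i\lambda_i$ with $j\le r$ and $(c,\lambda_i)=q(\lambda_i)$, and we take $\lambda_0=0$. By \eqref{ab} this chain adds $\sum n_iq(\lambda_i)=\|\mu\|$ to the height on the normalisation. This proves the last assertions. Q.E.D.

\section{Semistability and minimal models}

Here we identify the semistable models with those of least height. A {\em negative degeneration} of a point over an algebraically closed field $k$ is a model of the constant family over $k((s))$ whose height is smaller than that of the constant model.

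For a point of $\cP$ and an integral filtration $\nu$, the Rees bundle is a model with
\begin{equation}\label{rees}
h^+=-w(\nu),
\end{equation}
if the constant model is given height zero. By Proposition \ref{std}, an unstable bundle on a nodal curve therefore has a negative degeneration in $\cB$.

\begin{lem}\label{valuative} Let $\cY$ be a quasi-separated algebraic stack of finite type over $A$ with a line bundle. Suppose that $y\in\cY(K)$ has a model.
\begin{enumerate}
\item[(a)] If the heights of the models are bounded below, their infimum is attained.
\item[(b)] The closed fibre of a model of least height has no negative degeneration.
\item[(c)] If the heights are unbounded below, $y_{\bar K}$ has a negative degeneration.
\end{enumerate}
\end{lem}

\pf Take a smooth affine cover $U\to\cY$ which trivialises the line bundle, and an affine \'etale cover $I$ of $U\times_{\cY}\Spec K$. Generators of the $A$-algebra $\cO(U)$ give functions $f_j$ on $I$, and the fixed vector gives a unit $f$. For an algebraically closed valued extension $F$ of $\bar K$, put
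\[
\Sigma(F)=\{\val f(i): i\in I(F),\ \val f_j(i)\ge0\text{ for all }j\}.
\]
The set of heights is $\Sigma(\bar K)$. By quantifier elimination for algebraically closed valued fields \cite{Ro}, it is a finite union of intervals in $\Q$ with rational or infinite end points. Moreover $\Sigma(F)$ is the union of the same intervals in the value group of $F$.

Let $F$ have value group $\Q$ and residue field $\overline{k((s))}$. Composing with the $s$-adic valuation gives a finer valuation on $F$, with infinitesimal values.

(a) If the infimum $m$ were not attained, the finer valuation would attain $m+\epsilon$ for an infinitesimal $\epsilon>0$. The same point attains $m$ for the coarser valuation, which is a contradiction.

(b) Normalise the least height to be $0$. Pull $U$ back along the minimal model, obtaining a smooth space over the valuation ring. A negative degeneration gives a $\overline{k((s))}$-point of this space at which the $f_j$ are integral and $f$ is not. Lift it by Hensel's lemma to the coarser valuation ring of $F$. For the finer valuation, the lift gives a negative element of $\Sigma(F)$. This is impossible.

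(c) Take instead an $F$ whose value group has an element smaller than all of $\Q$. This element lies in $\Sigma(F)$. Divide the value group by the convex hull of $\Q$. The valuation becomes trivial on $\bar K$, and we have a point with $\val f_j\ge0>\val f$. By quantifier elimination such a point exists over $\overline{\bar K((s))}$. Q.E.D.

\begin{lem}\label{interp} Let $E,E'$ be models of $E_K$. After a finite extension, and after pull-back to a common curve $\cX'$, there is a $\Gm$-equivariant family of bundles on modifications of $\cX'$ over $\Spec A[a,b]/(ab-\pi)$ which is $E$ where $a\ne0$ and $E'$ where $b\ne0$. Here $a$ and $b$ have opposite weights.
\end{lem}

\pf Let $\overline H$ be the wonderful compactification of the adjoint group over $\Z$. It is covered by translates of a cell $U^-\times\A^r\times U^+$, where $U^\pm$ are opposite maximal unipotent subgroups and $\A^r$ is a toric variety of the adjoint torus \cite{Li}. The generic isomorphism between $E$ and $E'$ is a rational section of a bundle with fibre $\overline H$. By (F2), choose $\cX'$ so that this section is regular.

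Let $R$ be the strict henselisation of $\cX'$ at a closed point. By the form of the cell, the isomorphism is given in suitable frames by some $\gamma\in T(R[1/\pi])$. Up to $T(R)$, this is a monomial in $\pi$, or a monomial in $\pi$ and $x$ at a node $xy=\pi^m$.

Now base change $\cX'$ to $A[a,b]/(ab-\pi)$. At each node $xy=a^mb^m$, blow up the ideal $(x,a^m)$. The two charts are
\[
x=a^mu,\ \ uy=b^m\qquad\text{and}\qquad xu'=a^m,\ \ y=u'b^m.
\]
We obtain an equivariant nodal family, changed only over the origin. Away from the origin, glue $E$ and $E'$ along $ab\neq0$.

In each chart, both $\pi$ and $x$ are products of a unit on $\{a\ne0\}$ and a unit on $\{b\ne0\}$. So $\gamma$ factors in the same way. Hence, near any point of the central fibre, the glued bundle is trivial off that fibre, and it extends. The central fibre has depth two, so these extensions are unique. They therefore glue, and the result is equivariant. Q.E.D.

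\begin{thm}\label{min} {\rm(a)} A model has semistable closed fibre if and only if it has least height among all models.

{\rm(b)} If $E,E'$ are two such models, then $L_E=L_{E'}$. Every section of a power of $L$ on the closed fibre $\cB_k$ takes the same value at $E_k$ and at $E'_k$.
\end{thm}

\pf A model of least height has semistable closed fibre by \eqref{rees} and Lemma \ref{valuative}(b), applied to the quasi-compact open substacks of $\cB$.

Conversely, let $E_k$ be semistable and let $E'$ be any model. By Lemma \ref{pull} we may pass to the curve $\cX'$ of Lemma \ref{interp}. On the family given there, $L$ has a homogeneous generator $\epsilon$. If $a^j\epsilon$ is invariant, it generates $L_E$, while $b^{-j}\epsilon$ generates $L_{E'}$. So $h(E')-h(E)=j\val\pi$.

Along $b=0$ we get a model of the constant family $E_k$, of height $j$. The model it induces on the normalisation is equivariant, and so is the Rees bundle of a filtration $\nu$. Proposition \ref{std} and \eqref{rees} give $j\ge-w(\nu)\ge0$. This proves (a).

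In (b) we have $j=0$. A section on $\cB_k$, divided by the appropriate power of $\epsilon$, gives an invariant function on $\Spec k[a,b]/(ab)$, which is constant. Pull-back to $\cX'$ does not change the value of a section, since every modification is a specialisation of the identity. Q.E.D.

\section{Semistable reduction theorem}

We treat equisingular families first. The general case then follows from Zariski's connectedness theorem.

\begin{prop}\label{equi} If $\cX$ is equisingular and $E_K$ is semistable, then $E_K$ has a model with semistable closed fibre.
\end{prop}

\pf By Proposition \ref{std} and Theorem \ref{min}, we must show that $h^+$ has a minimum. Models on the normalisation exist, because after a finite extension the bundle is generically trivial and (F1) applies.

Let $\cP_{\le c}\subset\cP$ be defined by $(\kappa_v,\kappa_v)\le c$ for all $v$. It is of finite type. The geometric generic fibre has no negative degeneration in $\cB$, by Theorem \ref{min}, and hence none in $\cP$, by Proposition \ref{std}. So by Lemma \ref{valuative}, $h^+$ has a minimum on the models in $\cP_{\le c}$ whenever there are any.

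Take a minimiser, and let $\nu$ be the canonical filtration of its closed fibre on one $X_v$. The Rees bundle of an integral multiple of $\nu$ stays in $\cP_{\le c}$. Lemma \ref{valuative}(b) gives $w(\nu)\le0$, so $(\kappa_v,\kappa_v)\le C\|\kappa_v\|$ with $C$ independent of $c$. Thus all these minimisers lie in one $\cP_{\le c_0}$, and the minimum there is a global minimum. Q.E.D.

\begin{lem}\label{exist} A nodal curve of genus at least one carries a semistable bundle of every type $\tau$.
\end{lem}

\pf If some $X_v$ has positive genus, take a semistable bundle of type $\tau$ on it, the trivial bundle on the other components, and any gluing.

Otherwise the curve contains a cycle of lines. Let $\omega$ be a Coxeter element. Since $1-\omega$ is invertible on $Y_\Q$, there is a $\theta$ such that $\theta-\omega\theta$ lies in $Y$ and represents $\tau$. Translating $\theta$ by $Y$ does not change this class, so we may assume $\theta\in\Omega$.

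Put the $T$-bundle of degree $\theta-\omega\theta$ on one line of the cycle and the trivial bundle on every other component. Glue by a representative of $\omega$ at the next node of the cycle, and within $T$ elsewhere. On a cyclic \'etale cover of the cycle this becomes a $T$-bundle whose non-zero degrees are successively $\omega^i\theta-\omega^{i+1}\theta$. It is balanced, hence semistable by Lemma \ref{bal}(a) and Theorem \ref{min}. The inequality of Definition \ref{ss} descends to the cycle. The remaining components contribute non-positive degrees, and the remaining nodes non-negative distances. Q.E.D.

Let $S$ be an integral, normal, excellent affine scheme with generic point $\eta$. Let $\cX/S$ be a nodal curve with smooth generic fibre of genus at least one. Fix $\tau$, and assume that the moduli space $M_\eta$ of type $\tau$ and its classifying map are defined over $k(\eta)$. Let $\xi$ be the generic point of $M_\eta$.

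Choose an integral projective $S$-scheme $Z_0$ whose generic fibre contains $M_\eta$ as a dense open set. Choose a smooth affine cover $U$ of the part of $\cU$ of type $\tau$, and let $U_\xi$ be the fibre of $U_\eta\to M_\eta$ over $\xi$.

\begin{prop}\label{cover} There is a projective birational morphism $Z\to Z_0$, with $Z$ normal, such that the schematic closure $\Gamma$ of $U_\xi$ in $U\times_SZ$ is faithfully flat over $Z$.
\end{prop}

\pf By the flattening theorem \cite{RG} we can make $\Gamma\to Z$ flat. Its image $Z^\circ$ is then open. The fibres $Z_s$ are connected, by Zariski's theorem. It suffices to show that each $Z_s^\circ$ is non-empty and closed in $Z_s$.

We use the following observation. Consider a trait in $\cB^{ss}\times_SZ$ whose generic point comes from $U_\xi$. Then its closed point lies over $Z^\circ$. Indeed, by Proposition \ref{std} and Theorem \ref{min} the generic bundle has a model in $\cU$. This model lifts to $U$ and gives a trait in $\Gamma$.

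The bundle of Lemma \ref{exist} is a specialisation of the generic bundle, because $\Bun_H(\cX/S)$ is smooth over $S$. Since $Z$ is proper, the observation shows that $Z_s^\circ$ is non-empty.

Next take a trait in $Z_s$ whose generic point lies in $Z^\circ_s$. After extending the trait, lift this point to $\Gamma$. We get a semistable bundle on a curve obtained from $X_s$ by inserting chains, and this curve extends equisingularly over the trait. By Proposition \ref{equi}, the trait lifts to $\cB^{ss}\times_SZ$. The closed point of the lift lies in the closure of the image of $U_\xi$, so it is the closed point of a trait as in the observation. Thus $Z_s^\circ$ is stable under specialisation, and hence closed. Q.E.D.

\begin{thm}\label{red} Let $\cX$ be a nodal curve over $A$ with smooth generic fibre, and let $E_K$ be semistable. Then $E_K$ has a model with semistable closed fibre on a curve obtained from $\cX$ by replacing each node with a chain of at most $r$ lines.
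\end{thm}

\pf In genus zero $E_K$ is geometrically trivial, and the trivial model will do. Otherwise, after a finite extension, apply Proposition \ref{cover} with $S=\Spec A$. After further finite extensions, the point $[E_K]$ of $M_\eta$ lifts to an $A$-point of $Z$, and then to one of $\Gamma$. So some bundle with the same moduli point as $E_K$ has a model of least height.

By (F5), Theorem \ref{min} and Proposition \ref{std}, it remains to prove the following. If $G_K$ is the graded bundle of a filtration of degree zero of $E_K$, then the models of $E_K$ and of $G_K$ have the same set of heights. Here we compare heights by means of an invariant trivialisation of $L$ on the Rees family over $\A^1_K$, which exists because the degree is zero.

Given a model of $E_K$, extend the filtration to a modification by (F2). The Rees family over $\A^1_A$ gives a model of $G_K$ of the same height.

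Conversely, lift a model of $G_K$ to a smooth affine chart $U'$ of $\cB$ on which $L$ is trivial. The space $U'\times_{\cB}\A^1_K$ is smooth over $\A^1_K$ and has a $K$-point above $0$. By the implicit function theorem it has arbitrarily close $K$-points above non-zero points of $\A^1_K$. The sufficiently close ones are integral in $U'$ and have the same height. They are models of $E_K$. Q.E.D.

\section{Theta functions on the normalisation}

In this section $X$ is a nodal curve over an algebraically closed field $k$ of any characteristic.

\begin{thm}\label{git} For every semistable point $(\wt E,g)$ of $\cP$, some positive power of $L^+$ has a section on $\cP$ which does not vanish at that point.
\end{thm}

\pf We attach to the point a vector in a representation of a reductive group and apply the Hilbert--Mumford criterion.

\medskip\noindent{\it Step 1: modified lattices.}
Let $\theta=(\theta_z)_{z\in D}$ be filtrations of the fibres $\wt E_z$ whose types are vertices of $\Omega$. Choose a parameter $t$ at $z$ and a formal frame in which $\theta_z\in Y_\Q$. For $0\le j<N$, replace the lattice $V[[t]]$ by
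\[
\bigoplus_\alpha t^{-\lfloor\alpha(\theta_z)+j/N\rfloor}V_\alpha[[t]],
\]
where $\alpha$ runs over the roots and zero. Since $|\alpha(\theta_z)|\le1$, this lattice is stable under the loops whose value at $t=0$ lies in $P(\theta_z)$, as one checks on root subgroups. We obtain vector bundles
\[
\cE(-D)\subset\cE^j_\theta\subset\cE(D)
\]
which depend algebraically on $(\wt E,\theta)$.

Let $\cO(m)$ have degree $m$ on each $X_v$, and put $\chi_v=\chi(X_v,\cO(m))$. As $\sum_j\lfloor\alpha(\theta_z)+j/N\rfloor=N\alpha(\theta_z)$, we have
\[
\bigotimes_j\det R\Gamma(\cE^j_\theta(m))\simeq L^{-N}\otimes\Lambda_\theta .
\]
Here $\Lambda_\theta$ is the line on which each $P(\theta_z)$ acts by the character $N\theta_z$. These lines form an anti-ample line bundle $\Lambda$ on the scheme $\rm Fl$ of all $\theta$, which is a finite disjoint union of flag varieties.

\medskip\noindent{\it Step 2: the vector.}
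We work on the open part of $\cP$ where $H^1(\cE(m-D))=0$. For large $m$ it contains our point, and its complement has codimension at least two by (F4). Since $\cP$ is smooth, sections on this open part extend to $\cP$.

Put $W_v=H^0(X_v,\cE(m+D))$ and $W=\bigoplus W_v$. The Pl\"ucker vectors of the subspaces $H^0(\cE^j_\theta(m))\subset W$ give
\[
\Phi\in L^N\otimes H^0({\rm Fl},\Lambda^{-1})\otimes(\textstyle\bigwedge W)^{\otimes N}.
\]
Choose multihomogeneous generators of $k[V^{\oplus n}]^H$, including the determinant. Raise them to powers so that they have the same total degree $a$. Evaluating the resulting functions $f$ on $n$-tuples of sections gives polynomial maps
\[
W_v^{\oplus n}\to H^0\bigl(X_v,\cO(m+D)^{a}\bigr).
\]
Let $\Psi_v$ be the collection of these maps, and put
\[
x=\Bigl(\Phi\otimes\bigotimes_eg_e\Bigr)^{\otimes a}\otimes\bigotimes_v\Psi_v^{\otimes Nn\chi_v}.
\]
This is a vector, with values in $(L^+)^a$, in a representation of $\prod_vGL(W_v)\times H^D$. Homogeneous invariants of $x$ are sections of powers of $L^+$. It therefore suffices to show, for large $m$, that $\ord x\le0$ for every cocharacter $(\gamma,\zeta)$ of this group.

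\medskip\noindent{\it Step 3: approximation by a filtration of $\wt E$.}
Fix $v$. Choose $\gamma$-eigenvectors $u_1,\dots,u_n\in W_v$ successively, each of the largest weight subject to being generically independent of the previous ones. Let $\gamma_1\ge\dots\ge\gamma_n$ be their weights. For $c\in\Q^n$ put
\[
\rho_v(c)=\frac na\max_f\sum_ia_ic_i-\sum_ic_i ,
\]
where $f$ runs over the chosen functions with $f(u_1,\dots,u_n)\ne0$, and $(a_i)$ is the multidegree of $f$. The determinant shows that $\rho_v\ge0$. Moreover
\begin{equation}\label{psi}
\frac na\ord\Psi_v\le-\sum_i\gamma_i-\rho_v(\gamma).
\end{equation}

Only finitely many functions $\rho_v$ can occur. They are piecewise linear and unchanged by adding constant vectors. Subdivide the cone of decreasing vectors of sum zero into rational cones on which all of them are linear. Expand $\gamma$, modulo constants, along the rays of one such cone, and separate the rays on which $\rho_v$ vanishes from the others. This gives
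\[
\gamma=\text{constant}+\gamma'+\gamma'',\qquad\rho_v(\gamma')=0,\qquad\gamma''_1-\gamma''_n\le C\rho_v(\gamma),
\]
with $\gamma',\gamma''$ decreasing and of sum zero. Here and below, $C$ denotes constants independent of $m$, $\gamma$ and $\zeta$.

We claim that the filtration of $\cE$ which gives $u_i$ the weight $\gamma_i'$ comes from a filtration $\nu$ of $\wt E$. To see this, scale $\gamma'$ to be integral. All invariants of the frame $(s^{-\gamma'_i}u_i)$ are regular at $s=0$, and its determinant is independent of $s$. So the Rees bundle over $k(X_v)$ has an equivariant reduction to the adjoint group, which is a closed subgroup of $SL(V)$. The claim follows from (F3) at the generic point, and then on $X_v$ by properness of the flag variety.

\medskip\noindent{\it Step 4: the estimate.}
Let $\cG$ be one of the bundles $\cE^j_\theta$ on $X_v$. Let $\cG_i\subset\cG$ and $\cE_i\subset\cE$ be the subbundles generically spanned by $u_1,\dots,u_i$. Put $\gamma_{n+1}=0$. By the choice of the $u_i$,
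\begin{equation}\label{pl}
\ord_\gamma\det H^0(\cG(m))\le\sum_{i=1}^n(\gamma_i-\gamma_{i+1})\,h^0(\cG_i(m)).
\end{equation}

Fix $c$ as in Lemma \ref{fan}. For $m$ large, uniformly in $\theta$ and in the $u_i$, we have
\begin{equation}\label{h0}
h^0(\cG_i(m))-i\chi_v\le\max(\deg\cE_i,-c)+\deg\cG_i-\deg\cE_i\le C.
\end{equation}
If $H^1(\cG_i(m))=0$, this is Riemann--Roch. Otherwise $\cG_i(m)$ has a non-zero map to the canonical bundle, with kernel of rank $i-1$. Now $\cE(D)$ embeds in a sum of copies of a fixed line bundle, and a subsheaf of rank $i-1$ embeds in $i-1$ of these copies. Hence $h^0(\cG_i(m))\le(i-1)\chi_v+C$. This implies \eqref{h0}, because $\deg\cG_i-\deg\cE_i$ is bounded.

We now average over $j$. For $i=n$ the left side of \eqref{h0} has average zero. Splitting $\theta_z$ and $\nu_z$ by a common torus shows that the average of
\[
\sum_{i<n}(\gamma'_i-\gamma'_{i+1})(\deg\cG_i-\deg\cE_i)
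\]
is $\sum_{z\in D\cap X_v}(\theta_z,\nu_z)$. Finally, evaluation at $\theta$ is a functional on $H^0({\rm Fl},\Lambda^{-1})$ of $\zeta$-order $N\sum_z(\theta_z,\zeta_z)$. Combining these facts with \eqref{pl}, we get for every $\theta$
\[
\frac{\ord\Phi}N\le\sum_v\Bigl(\chi_v\sum_i\gamma_i+C\rho_v(\gamma)\Bigr)+\deg_c\nu+\sum_z\bigl((\theta_z,\nu_z)-(\theta_z,\zeta_z)\bigr).
\]

In a torus which splits $\nu_z$ and $\zeta_z$, choose the vertex $\theta_z$ so that its term in the last sum is $-d(\nu_z,\zeta_z)$. By \eqref{dist},
\[
\sum_e\ord_\zeta g_e\le\sum_e\ord_\nu g_e+N\sum_zd(\nu_z,\zeta_z).
\]
Together with \eqref{psi}, this gives
\[
\frac{\ord x}{aN}\le w_c(\nu)+\sum_v(C-\chi_v)\rho_v(\gamma).
\]
The right side is at most zero for large $m$. Q.E.D.

\section{Gluing in characteristic $p$}

Now let $X$ be a stable curve over $k$, and let $\cB_X$ be the stack of bundles on its modifications. Locally in the smooth topology, $\cB_X$ is defined by equations $t_0\cdots t_j=0$ in disjoint sets of variables, one equation for each node of $X$. So it is reduced and Cohen--Macaulay, and $\Bun_H(X)$ is dense in it. The sections of \S7 extend to its normalisation. When $H$ is not simply connected, they may take different values on different branches.

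Let $\Bun^{\rm fr}$ be the stack of bundles on $\wt X$ with frames at $D$. The group $H^D$ acts on it. Let $G\subset H^D$ be the product of the diagonal subgroups, one for each node. The quotient by $G$ is $\Bun_H(X)$.

For even $\ell>0$, let $R_\ell$ be the sum of the $H^D$-submodules of $H^0(\Bun^{\rm fr},L^\ell)$ whose weights lie in $(\ell\Omega)^D$. The matrix coefficients of such modules span a finite-dimensional subspace of $k[H^D]$, so $R_\ell$ is the space of sections of a vector bundle on $\Bun_H(\wt X)$. Each component of this stack is integral and is dominated by a product of Schubert varieties of the affine Grassmannian \cite{DS}. Hence $R_\ell$ is finite-dimensional.

\subsection{\it Hecke operators}

Fix a parameter $t$ at $z\in D$. On bundles with a formal frame at $z$, an element $y\in Y$ acts by multiplying the frame by $t^y$ and modifying the bundle accordingly. The monomial basis trivialises the relative determinant of $t^yV[[t]]$ and $V[[t]]$ up to sign. So we get operators $t_z^y$ on sections of even powers of $L$. They are multiplicative, and $t_z^yt_z^{y'}=t_z^{y+y'}$. The operator $t^y_z$ commutes with the centraliser of $y$ up to the character $-\ell y$. In particular it shifts weights by $-\ell y$.

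Suppose that $y$ is minuscule, that is, $|\alpha(y)|\le1$ for all roots. Let $R_\ell^{z,y}$ be the sum of the weight spaces of $R_\ell$ whose weight $\chi_z$ at $z$ satisfies $(\chi_z,y)=\ell q(y)$. We claim that
\[
t_z^y:R_\ell^{z,y}\xrightarrow{\ \sim\ }R_\ell^{z,-y}.
\]
The value $\ell q(y)$ is the largest possible, so $R_\ell^{z,y}$ is fixed by the root groups with $\alpha(y)=1$. Its image is therefore fixed by the loops congruent to $1$ modulo $t$, and consists of sections on $\Bun^{\rm fr}$. The image is stable under $P(-y)$, and its weights $\chi_z-\ell y$ lie in $\ell\Omega$. The $H$-span of a subspace stable under a Borel subgroup has its weights in the convex hull of the Weyl conjugates of the weights of that subspace. So the image lies in $R_\ell$, and the inverse is $t_z^{-y}$.

Call a cocharacter of $G$ {\em elementary} if it is minuscule at one node $e$ and trivial at the others. For an elementary $y$ in the standard torus, put
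\[
R_\ell^y=R_\ell^{e^+,y}\cap R_\ell^{e^-,-y},\qquad \Theta_y=t_{e^+}^{\,y}\,t_{e^-}^{-y}:R_\ell^y\xrightarrow{\ \sim\ }R_\ell^{-y}.
\]
The two characters cancel, so $\Theta_y$ commutes with the centraliser $G_y$ of $y$ in $G$. These operators are compatible with the Weyl group, since all identifications are defined over $\Z$ up to sign. By conjugation we may thus define $R^y_\ell$ and $\Theta_y$ for every elementary cocharacter. We write $\sigma^y$ for the component of $\sigma$ in $R_\ell^y$.

\begin{lem}\label{descend} Every $\sigma\in R_\ell^G$ extends to the normalisation of $\cB_X$. It descends to $\cB_X$ if $\Theta_y\sigma^y=\sigma^{-y}$ for all elementary $y$.
\end{lem}

\pf Let $E$ be a trait in $\cB_X$ with generic point in $\Bun_H(X)$. By the condition on weights, $\sigma$ has valuation at least $-\ell\sum\|\mu_e\|$ with respect to $L^\ell_{\wt E}$. Since $h(E)\ge h^+(\wt E)$, it is regular on the trait. This proves the first assertion.

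As $\cB_X$ is Cohen--Macaulay, it remains to compare the two branches at the general double points. At such a point one line is inserted at a node $e$, and the bundle on this line is a $T$-bundle of minuscule or zero degree $-y$. Let $(\wt E,\varphi)$ be the bundle on $\wt X$, with formal frames extending the frames supplied by the line.

To reach this point along one branch, blow up $(e^+,0)$ in $\wt X\times\Spec k[[s]]$. Twist the constant bundle $(\wt E,\varphi)t^y_{e^+}$ by $y$ times the exceptional line. Along the section $e^+$ this multiplies the frame by $s^{-y}$, and by \eqref{ab} it raises the height by $q(y)$. In the limit only the weights with $(\chi_{e^+},y)=\ell q(y)$ survive. Since $\sigma$ is $G$-invariant, the limit is $(t^y_{e^+}\sigma^y)(\wt E,\varphi)$.

By symmetry, the limit along the other branch is $(t^y_{e^-}\sigma^{-y})(\wt E,\varphi)$. The identifications of determinants used here come from local computations with monomial lattices over $\Z$, so they are ambiguous only by signs. As $\ell$ is even, the hypothesis says that the two limits agree. Q.E.D.

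\subsection{\it A finite equivalence relation}

\begin{thm}\label{glue} Let $k$ have characteristic $p>0$. For every semistable point of $\cB_X$, some positive power of $L$ has a section on $\cB_X$ which does not vanish there.
\end{thm}

\pf Write the point as the closed fibre of a trait $E$ with generic point in $\Bun_H(X)$. By Theorem \ref{min} and Proposition \ref{std}, $h(E)=h^+(\wt E)$, and this is the least value of $h^+$. By Lemma \ref{valuative}(b) and \eqref{rees}, the closed point of the model in $\cP$ is semistable. Theorem \ref{git} now gives, for some even $\ell$, a section $\sigma$ of $L^\ell$ on $\Bun_H(X)$ which is a unit on the trait. It is a polynomial of degree $\ell/N$ in each $g_e$, so it lies in $R_\ell^G$.

Let $I$ be the dual of $R_\ell$, and let $I^y\subset I$ be the summand dual to $R^y_\ell$. Write again $\Theta_y:I^y\to I^{-y}$ for the contragredient isomorphism. The subspace $I^y$ is fixed by the cocharacter $y$.

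A vector of $I^y$ with closed $G_y$-orbit has closed $G$-orbit. Otherwise Kempf's optimal parabolic subgroup \cite{Ke} would contain $y$, and an optimal cocharacter could be chosen in $G_y$. In particular, only the vertex of the cone $I^y/\!/G_y$ maps to the vertex of $Q=I/\!/G$. So the two maps
\[
I^y/\!/G_y\rightrightarrows Q,
\]
given by the inclusion and by $\Theta_y$, are finite. There are finitely many such pairs, since the elementary cocharacters form finitely many conjugacy classes.

We claim that the equivalence relation they generate on $Q$ has classes of bounded size. Represent the points of a non-zero class by vectors with closed orbits. Choose such a vector $u$ whose stabiliser has the largest rank. Let $T_0$ be a maximal torus of that stabiliser; we may take it in the standard torus.

A step from $u$ uses a cocharacter $y$ which fixes $u$. Conjugating by the stabiliser, we may assume that $y$ lies in $T_0$. Then $\Theta_yu$ is fixed by $T_0$, and $T_0$ is again a maximal torus of the stabiliser, by the choice of $u$. So the whole class is represented by vectors
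\[
\Theta_{y_j}\cdots\Theta_{y_1}u,\qquad y_i\text{ in }T_0 .
\]
Such a vector depends only on $\sum y_i$, because the operators $t^y_z$ compose additively. This sum lies in a fixed finite set, because the shifted weights remain in $(\ell\Omega)^D$. The claim follows.

The relation is therefore a finite union of composites of finite correspondences, and so is a finite set-theoretic equivalence relation. In characteristic $p$, such a relation on a scheme of finite type has a quotient, and the quotient map is finite \cite[Theorem 6]{Ko}. Here the quotient is affine, by Chevalley's theorem. Thus $k[Q]$ is finite over the graded subring of functions constant on the classes.

A homogeneous element of degree $j$ of this subring gives an element of $R_{j\ell}^G$, whose component in $R_{j\ell}^y$ is obtained by restricting the polynomial to $I^y$. So it satisfies the condition of Lemma \ref{descend} and is a section on $\cB_X$. Now take a homogeneous integral equation for $\sigma$ over the subring. Since $\sigma$ is a unit on our trait, so is one of the coefficients of positive degree. Q.E.D.

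\section{Construction of the moduli space}

Fix $g\ge2$ and $\tau$, and let $\cF$ be as in the Introduction. By Proposition \ref{open} it is algebraic. It is smooth over $\Z$ and flat over $\Mg$, and its geometric generic fibre is irreducible.

\begin{thm}\label{mod} The morphism $\cF\to\Mg$ has a factorisation $\cF\xrightarrow{\phi}M\to\Mg$ with the properties {\rm(a)--(d)} stated in the Introduction.
\end{thm}

We use two results on semiampleness.

\begin{enumerate}
\item[(S1)] Let $Z$ be proper over an excellent scheme $S$. A line bundle on $Z$ is relatively semiample if it is so on $Z\otimes\Q$ and is semiample on every fibre of positive characteristic (\cite[Theorem 1.2]{Wt}, extending \cite{CT}).

\item[(S2)] Let $f:Z\to S$ be a proper surjection of complex varieties. Let $(Z,\Delta)$ be a sub-klt pair with discrepancy b-divisor $\mathbf D$, and let $\cL$ be an $f$-nef line bundle. Suppose that $j\cL-(K_Z+\Delta)$ is $f$-nef and $f$-big for some $j>0$. Suppose also that $f_*\cO(\lceil\mathbf D\rceil+j\cL)\subset f_*\cO(j\cL)$ for all large $j$. Then $\cL$ is $f$-semiample \cite[Theorem 2.1]{Fu}.
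\end{enumerate}

\subsection{\it Two lemmas}

\begin{lem}\label{ample} For a smooth curve $X$ of genus $g$, a power of $L$ descends to an ample line bundle on the projective variety $M_X(H)^\tau$. Its sections extend to the part of $\cB_X$ of type $\tau$.
\end{lem}

\pf Projectivity follows from (F5) and Theorem \ref{red}. Write $L=\bigotimes L_i$ according to the simple factors of the adjoint group. The $L_i$ form a rational basis of the Picard group of $\Bun_H(X)^\tau$ \cite{BH}. By Theorem \ref{git}, applied to each factor, they are semiample on the semistable locus. So powers of them descend to semiample line bundles. Some rational combination of these is ample, and hence so is their sum. Sections extend over the unstable locus by (F4), and then to $\cB_X$ by Lemma \ref{descend}. Q.E.D.

\begin{lem}\label{dm} The stack $\cF_{\mathbf C}$ has finite stabilisers outside a closed subset of codimension at least two.
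\end{lem}

\pf On a smooth curve, the bundles with infinite automorphism group have codimension at least two \cite[2.1.2]{BD}, \cite{Gz}. It remains to consider a general bundle on a stable curve with one node. Each $X_v$ then has positive genus.

A general bundle on $X_v$ has no non-zero nilpotent section of $\cE$. Indeed, such a section would give a Jacobson--Morozov reduction to a parabolic subgroup $P$ which persists in all first order deformations. This forces $H^1(\cE/{\rm ad}\,E_P)=0$. But the dual of this space contains the product of the section with a non-zero regular $1$-form.

So the identity component of the automorphism group is a torus, and its Lie algebra embeds in a Cartan subalgebra of each fibre. Two Cartan subalgebras in general position meet in zero. Hence a general gluing has no infinitesimal automorphisms. Q.E.D.

\subsection{\it Proof of Theorem \ref{mod}}

Let $S$ be a connected affine scheme \'etale over $\Mg$, and write $\cF$ for $\cF_S$. By Lemma \ref{ample}, $M_\eta$ is the Proj of the ring of sections of $L$, so it is defined over $k(\eta)$. Take $Z$ and $\Gamma$ as in Proposition \ref{cover}.

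\medskip\noindent{\it Step 1: a line bundle on $Z$.}
A faithfully flat morphism of finite type has sections Zariski locally after a finite surjective base change. So there is a finite normal Galois cover $Z'\to Z$ and an open covering $\{Z'_i\}$ of $Z'$, with families $E_i:Z'_i\to\cF$ which generically induce the map to $M_\eta$.

The generic bundle is stable, so all bundles over $\xi$ are geometrically isomorphic. Choose $\ell$ such that $L^\ell$ descends to $M_\eta$. By Theorem \ref{min}, the line bundles $L^\ell_{E_i}$ agree on overlaps in codimension one, and hence everywhere. For the same reason the line bundle they define on $Z'$ is Galois invariant. After multiplying $\ell$ by the degree of the cover, it descends to a line bundle $\cL$ on $Z$. Theorem \ref{min} also gives:
\begin{quote}
$(*)$ On every trait in $\cF$ whose generic point lies over $\xi$, the lattice $L^\ell$ equals the pull-back of $\cL$ by the induced map to $Z$.
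\end{quote}
On the generic fibre, $\cL$ is the pull-back of an ample line bundle on $M_\eta$. So $\cL$ is relatively big.

\medskip\noindent{\it Step 2: fibres of characteristic $p$.}
Let $s$ be a geometric point of $S$ of positive characteristic. A section of a power of $L^\ell$ on $\cB_{X_s}$ pulls back to each $Z'_{i,s}$. Any point of an overlap is the closed point of a trait through the generic point of $Z'$. So the pull-backs agree there, by Theorem \ref{min}(b), and they glue on the reduced fibre.

By Theorem \ref{glue} these sections have no common zero. In characteristic $p$ semiampleness is unaffected by nilpotents, so $\cL$ is semiample on $Z'_s$. Every point of $S$ specialises to one of positive characteristic. Hence $\cL$ is nef on all fibres.

\medskip\noindent{\it Step 3: characteristic zero.}
Extend scalars to $\mathbf C$ and work on one component of $S$. Outside codimension two, $\cF$ is an open substack of $\Bun_H(\cX/S)$. Its relative canonical bundle is therefore $L^{-1}$. A rational relative top form on $Z$ thus gives a rational section of the $\Q$-line bundle $-\cL/\ell$. Comparing the two divisors defines $\Delta$ with
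\[
K_{Z/S}+\Delta=-\cL/\ell .
\]

Let $F$ be a prime divisor over $Z$. On a generically finite cover, with ramification index $e$ along $F$, we have a generically \'etale map to $\cF$ defined at the generic point of a divisor above $F$. Its relative cotangent complex is perfect in degrees $[-1,0]$, so its Jacobian is regular. Since a local generator of the canonical bundle at $F$ vanishes to order $e-1$ on the cover, $(*)$ shows that the discrepancy of $F$ is at least $1/e-1$. Equality holds if the map is \'etale. In particular $(Z,\Delta)$ is sub-klt.

By Lemma \ref{dm}, every prime divisor of $\cF$ meets an \'etale chart. It therefore defines a divisor $F$ whose discrepancy lies in $(-1,0]$. So a section of $\lceil\mathbf D\rceil+j\cL$ has no pole on $\cF$, and is a section of $L^{j\ell}$ there. Pulling it back by the $E_i$ shows that it is a regular section of $\cL^j$. The hypotheses of (S2) now hold, and $\cL$ is relatively semiample in characteristic zero.

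\medskip\noindent{\it Step 4: the space $M$.}
By (S1), $\cL$ is relatively semiample on $Z'$. Taking norms, it is so on $Z$. Let $c:Z\to M$ be the associated contraction, with $c_*\cO_Z=\cO_M$. Then $M$ is normal and projective over $S$, with connected fibres.

By $(*)$, the sections of a base point free power of $\cL$ are regular on $\cF$ and have no common zero there. They define $\phi:\cF\to M$, and $\phi\circ E_i$ is the map induced by $c$. So $\phi$ is surjective. A function on the inverse image of an open set $M_0\subset M$ is a rational function on $M$ which is regular on $c^{-1}(M_0)$. Hence $\phi_*\cO_{\cF}=\cO_M$, which proves (b).

It follows that $M={\rm Proj}\bigoplus_jH^0(\cF,L^j)$. These sections can be computed on the quasi-compact stack $\cU\cap\cF$, whose complement has codimension at least two. So the construction commutes with \'etale base change and descends to $\Mg$.

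For a trait dominating $S$, the stack $\cF_A$ is flat over $A$ with irreducible generic fibre. So it is irreducible, and so is its image $M_A$. The closed fibre of $M_A$ then has pure dimension $(g-1)\dim H$. This proves (a).

\medskip\noindent{\it Step 5: smooth fibres.}
Let $X=X_s$ be smooth. Then $\phi$ induces a surjection $M_X(H)^\tau\to M_s$, which is finite by Lemma \ref{ample}.

By Theorem \ref{min}(b) and Lemma \ref{ample}, two semistable limits on $X$ of the same bundle define the same point of $M_X(H)$. So the moduli point of $E_i$ at a point of $Z'_s$ depends only on the image of that point in $Z_s$. We get a continuous map $Z_s\to M_X(H)^\tau$. It is surjective, because every semistable bundle of type $\tau$ on $X$ is a limit of the generic bundle. The fibres of $c$ are connected, so the fibres of $M_X(H)^\tau\to M_s$ are connected as well as finite. This proves (c).

\medskip\noindent{\it Step 6: the universal property.}
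Let $H$ be simple and simply connected. The fibres of $\cF\to S$ are then irreducible, and $L$ spans the rational Picard group of the generic fibre. Since $S$ is regular, every prime divisor of $\cF$ is, locally on $S$, the zero set of a section of a power of $L^\ell$. By (b) it is the inverse image of a closed subset of $M$.

Let $\psi$ be a morphism from $\cF$ to a separated scheme, and take an affine open subset of the target. The inclusion of its inverse image in the regular stack $\cF$ is affine, so the complement is a divisor unless the inverse image is empty. The inverse image is therefore $\phi^{-1}(M_0)$ for an open set $M_0\subset M$. Since $\phi_*\cO_{\cF}=\cO_M$, the map $\psi$ factors uniquely through each such $M_0$. These sets cover $M$, and (d) follows. Q.E.D.

\end{document}
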